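\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{Im}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cF{\mathcal F}
\newcommand\cN{\mathcal N}
\newcommand\cC{\mathcal C}
\newcommand\La{\Lambda}
\newcommand\e{\mathrm e}
\newcommand\Hf{H_{\mathrm f}}
\newcommand\HS{\mathrm{HS}}
\newcommand\wh{\widehat}
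\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}

\title{Localization of the Holstein polaron in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a lattice particle in a random potential, coupled to a quantum oscillator at every site (the disordered Holstein model). In one dimension we prove, for all values of the hopping, the disorder, the coupling and the oscillator frequency, that the entire spectrum is pure point and that the particle is dynamically localized in every bounded energy range, uniformly in the state of the oscillators. In higher dimensions the same conclusions hold near the bottom of the spectrum for all parameters, and in any bounded energy range for small hopping. The proof adapts the induction on the energy that Elgart and Klein developed for the XXZ chain. In one dimension a martingale argument takes the place of their small parameter.
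\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An electron in a disordered solid is scattered by impurities, and it also exchanges energy with the vibrations of the lattice. The first effect can localize it \cite{An}. The second is the usual mechanism by which localized electrons conduct at positive temperature. It is natural to ask whether localization survives the coupling to the lattice when only a finite amount of energy is available. The standard model for this question is Holstein's polaron \cite{Ho} in a random potential; see, e.g., \cite{BF} for the physics.

Without the lattice vibrations there are three classical regimes of localization: strong disorder, the edges of the spectrum, and one dimension at any disorder \cite{GMP,KS,CKM}. We refer to \cite{AWbook} for an account. Results at arbitrary disorder have recently been obtained in two dimensions \cite{OAI} and for long-range hopping on the line \cite{JS}, again for a single particle without a field. For a fixed number of interacting particles, localization was established in \cite{AW,CS} in perturbative regimes.

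For the Holstein model itself, the closest earlier work is that of Mavi and Schenker \cite{MS}. In a bounded energy range, and for sufficiently small hopping, they proved decay of fractional moments of the matrix elements of the resolvent, and deduced a form of dynamical localization for the position of the particle. Their estimates leave open the possibility of resonant tunneling between configurations of the oscillators (see also \cite{MS2}). To our knowledge, two questions have remained unanswered. Is the spectrum pure point, even for small hopping? And is the one-dimensional model localized at all energies and for all values of the parameters, as the Anderson model is?

The usual tools do not apply to either question. The number of phonons is neither conserved nor bounded, and the oscillators are identical, hence in exact resonance with each other. Transfer matrices act on an infinite-dimensional space but contain a single random parameter per site. That parameter multiplies a projection of infinite rank, so the Simon--Wolff argument \cite{SW} is not available.

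We answer both questions affirmatively. Informally, if $\chi_x$ restricts a state to the event that the particle is at $x$, we show in one dimension that
\begin{equation}\label{informal}
\E\Big(\sup_f\norm{\chi_xf(H)\chi_y^*}\Big)\le C\e^{-c\abs{x-y}}.
\end{equation}
Here $f$ runs over the Borel functions bounded by one that vanish above an arbitrary fixed energy, and the norm is the operator norm on the whole Fock space of the oscillators. We then show that \eqref{informal} implies pure point spectrum. We also treat the other two classical regimes, in any dimension.

Our starting point is the method that Elgart and Klein \cite{EK} introduced for the random XXZ spin chain, and pursued in \cite{EK2}. They express localization as quasi-locality of the resolvent, in operator norm, relative to projections onto the local vacuum. They dress the resolvent with that of a modified Hamiltonian, in which the few low-energy configurations have been lifted, so that Hilbert--Schmidt bounds can be used. Finally, they argue by induction on the energy: after a decoupling, an excitation left on one side lowers the energy available on the other. We use all three ideas, with phonons out of reach of the particle as the excitations.

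Three further steps are needed. First, we remove all volume factors from the a priori bound. In one dimension this leads to a criterion for localization which only requires the Green function to tend to zero, at no particular rate. Second, we verify this criterion without a small parameter. By the orthogonality of martingale increments, most sites have little influence on the Green function at the origin. By analyticity, this remains true when the potential at such a site is given a large imaginary value, which cuts the chain. Hence little amplitude can reach that site. This argument is related in spirit to Kotani theory \cite{Ko} and to the high barriers of Simon and Spencer \cite{SS}. Third, we obtain pure point spectrum from a second, deterministic, induction on the energy.

Our constants deteriorate as the energy grows, and we make no claim about states with a positive density of phonons. The absence of phonon dispersion, which is part of the definition of the model, is used throughout.

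The model and the results are stated in Section~\ref{secmodel}. Section~\ref{seckey} develops the induction step, and Theorem~\ref{thmmain} is proved in Section~\ref{secproof}. Its two corollaries are proved in Sections~\ref{secdyn} and~\ref{secpp}.

The letters $C,c,\kappa$ denote positive finite constants that may differ at each occurrence. They may depend on the parameters of the model, on the upper bound for the energy, and on the exponent $s$ of a fractional moment. They never depend on sites, subsets of $\Z^d$, length scales, or the energy within the given range.

\section{Model description and main results}\label{secmodel}

\subsection{Model description}

For $x\in\Z^d$ let $\abs x$ be the maximum norm and $B_r(x)=\{y\in\Z^d:\abs{y-x}\le r\}$. We write $x\sim y$ for nearest neighbors, and $S^c=\Z^d\setminus S$.

Let $\cF$ be the bosonic Fock space over $\ell^2(\Z^d)$. Its standard basis is indexed by the finitely supported functions $m:\Z^d\to\N_0$. Let $b_u$ be the annihilation operator at $u$, and let $\cN_S=\sum_{u\in S}b_u^*b_u$. The projections onto the states with no phonon in $S$, and with at least one, are
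\[
P_+^S=1_{\{0\}}(\cN_S),\qquad P_-^S=1-P_+^S .
\]
Given a frequency $\nu>0$ and a coupling $g\ge0$, we set
\[
\Hf=\nu\cN_{\Z^d},\qquad w_x=-g(b_x+b_x^*).
\]
The sign of $g$ is immaterial, since $b_u\mapsto-b_u$ is unitarily implemented.

\begin{definition}
Let $t>0$, and let $\{V_x\}_{x\in\Z^d}$ be independent random variables with a common bounded, compactly supported density $\rho$. The disordered Holstein Hamiltonian on $\La\subset\Z^d$ acts on $\ell^2(\La;\cF)$ by
\begin{equation}
(H_\La\psi)(x)=-t\sum_{y\in\La,\ y\sim x}\psi(y)+(V_x+\Hf+w_x)\psi(x).
\end{equation}
We write $H=H_{\Z^d}$.
\end{definition}

The strength of the disorder is contained in $\rho$, whose support may be arbitrarily narrow. Only the particle is confined to $\La$; all the oscillators are kept. We have
\begin{equation}\label{relbd}
\norm{w_x\xi}\le\tfrac12\norm{\Hf\xi}+C\norm\xi,\qquad H_\La\ge\tfrac12\Hf-C_0,
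\end{equation}
where $C_0=2d\max(t,1)+\max_{v\in\supp\rho}\abs v+2g^2/\nu$. In particular, $H_\La$ is self-adjoint on the domain of $\Hf$.

Let $v_0=\min\supp\rho$, and let $E_0$ be the bottom of the spectrum of $H$ for the constant potential $v_0$. Then $H_\La\ge E_0$ for all $\La$. Almost surely $V$ is arbitrarily close to $v_0$ on arbitrarily large cubes, so $\inf\sigma(H)=E_0$.

Define $\chi_x:\ell^2(\La;\cF)\to\cF$ by $\chi_x\psi=\psi(x)$, and set
\[
R_\La(z)=(H_\La-z)^{-1},\qquad G_\La(x,y;z)=\chi_xR_\La(z)\chi_y^* .
\]
Thus the Green function takes values in the bounded operators on $\cF$. We set it equal to zero unless $x,y\in\La$.

For finite $\La$, the oscillators in $\La^c$ are decoupled from the rest of the system:
\begin{equation}\label{spect}
H_\La=H_\La^0\otimes1+1\otimes\nu\cN_{\La^c}.
\end{equation}
Here $H^0_\La$, which we identify with the restriction of $H_\La$ to $\Ran P_+^{\La^c}$, has compact resolvent. So $\sigma(H_\La)=\sigma(H_\La^0)+\nu\N_0$ is locally finite. Adding a constant to $V$ translates this set. By Fubini's theorem, a given $E\in\R$ is therefore almost surely not in $\sigma(H_\La)$.

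\subsection{Main results}

\begin{definition}
Let $E_*\in\R$. We say that $\Loc(E_*)$ holds if for each $s\in(0,1)$ there are $C,c>0$ such that
\begin{equation}\label{loc}
\E\norm{G_\La(x,y;E)}^s\le C\e^{-c\abs{x-y}}
\end{equation}
for all $E\le E_*$, all finite $\La\subset\Z^d$, and all $x,y\in\La$.
\end{definition}

\begin{theorem}[Localization for resolvents]\label{thmmain}
Fix $\nu$, $g$ and $\rho$.
\begin{enumerate}
\item[(a)] If $d=1$, then $\Loc(E_*)$ holds for every $t>0$ and every $E_*\in\R$.
\item[(b)] For every $d$ and $E_*\in\R$ there is $t_*\in(0,1]$ such that $\Loc(E_*)$ holds for $0<t\le t_*$, with constants independent of $t$.
\item[(c)] For every $d$ and $t>0$ there is $E_*>E_0$ such that $\Loc(E_*)$ holds.
\end{enumerate}
\end{theorem}

\begin{corollary}[Dynamical localization]\label{cordyn}
Assume $\Loc(E_*)$, and let $E'<E_*$. Let $\mathcal B(E')$ be the set of Borel functions $f$ with $\abs f\le1$ that vanish on $(E',\infty)$. Then
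\begin{equation}\label{dyn}
\E\Big(\sup_{f\in\mathcal B(E')}\norm{\chi_xf(H)\chi_y^*}\Big)\le C\e^{-c\abs{x-y}}\quad\text{for all }x,y\in\Z^d.
\end{equation}
\end{corollary}

\begin{corollary}[Pure point spectrum]\label{corpp}
Assume $\Loc(E_*)$. Almost surely, the spectral subspace of $H$ for $(-\infty,E_*)$ has an orthonormal basis of eigenvectors $\psi$ for which $\norm{\psi(x)}$ decays exponentially in $x$. In particular, for $d=1$ and all $t,\nu,g,\rho$, the entire spectrum of $H$ is almost surely pure point.
\end{corollary}

\begin{remark}
Part (b) is the regime studied in \cite{MS}. What we add there is the estimate in operator norm, on which the proof of Corollary~\ref{corpp} rests. We do not claim a rate of decay in the positions of the phonons.
\end{remark}

\section{Key ingredients for the proofs}\label{seckey}

\subsection{Three standard tools}

For finite $X\subset\La$, let $\partial X$ be the set of pairs $(u,u')$ with $u\in X$, $u'\in\La\setminus X$ and $u\sim u'$. For $x\in X$, $z\notin\sigma(H_X)$, and $\psi$ in the domain of $H_\La$, we have
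\begin{equation}\label{geo0}
\psi(x)=\chi_xR_X(z)1_X(H_\La-z)\psi+t\sum_{(u,u')\in\partial X}G_X(x,u;z)\psi(u').
\end{equation}
In particular, omitting the energy from the notation,
\begin{equation}\label{geo}
G_\La(x,y)=G_X(x,y)+t\sum_{(u,u')\in\partial X}G_X(x,u)G_\La(u',y).
\end{equation}
If $X=\La\cap B_r(x)$ with $r\ge1$, the sum has at most $Cr^{d-1}$ terms, and each has $\abs{u-x}=r$. At real energies $G_\La(x,y)^*=G_\La(y,x)$.

The Combes--Thomas estimate takes the form
\begin{equation}\label{CT}
\norm{G_\La(x,y;z)}\le\tfrac2\eta\,\e^{-c\eta\abs{x-y}}\quad\text{if}\quad 0<\eta\le\min\{1,\dist(z,\sigma(H_\La))\}.
\end{equation}
Indeed, conjugation by the bounded weight $u\mapsto\e^{a\min(\abs{u-x},\abs{y-x})}$ affects only the hopping term, and changes it by at most $2dt(\e^a-1)$ in norm. This is at most $\eta/2$ for $a=c\eta$. The on-site operators play no role in this argument. Note that \eqref{CT} implies $\Loc(E_*)$ for every $E_*<E_0$. For $E_*=-C_0-1$ the constants are uniform in $t\le1$.

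The third tool is the weak $L^1$ estimate of \cite[Section~3, in particular Proposition~3.2]{AENSS}, integrated against the density $\rho$. It is used in the same form in \cite{EK}.

\begin{lemma}\label{lemav}
Let $\La$ be finite, $x,y\in\La$ (possibly equal), $E\in\R$ and $s\in(0,1)$. Let $T_1,T_2$ be Hilbert--Schmidt operators on $\cF$ that do not depend on $V_x,V_y$. Then the average over these variables satisfies
\[
\E_{\{x,y\}}\norm{T_1G_\La(x,y;E)T_2}_{\HS}^s\le C\norm{T_1}_{\HS}^s\norm{T_2}_{\HS}^s,
\]
where $C$ depends only on $s$ and $\rho$.
\end{lemma}

\subsection{Dressing the resolvent}

For the rest of this section we fix $E_*$ and an energy $E\in[-C_0-1,E_*]$; lower energies are covered by \eqref{CT}. The set $\La$ is finite, and resolvents are taken at $E$ unless another energy is shown.

Let $K=2(C_0+\abs{E_*}+1)$, and define
\[
Q=1_{[0,K]}(\Hf),\qquad\wh H_\La=H_\La+KQ,\qquad\Pi^x_r=P_+^{B_r(x)^c}.
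\]
Thus $\Pi_r^x$ projects onto the states whose phonons all lie within distance $r$ of $x$. The projections $Q$ and $P_\pm^S$ commute with each other. Since $Q$ allows at most $K/\nu$ phonons,
\begin{equation}\label{rank}
\Rank\big(QP_+^{S^c}\big)\le(\abs S+1)^{K/\nu}\quad\text{for finite }S.
\end{equation}
By \eqref{relbd}, $\wh H_\La-E\ge1$. Its inverse $\wh R_\La$, with kernel $\wh G_\La$, satisfies \eqref{geo} and \eqref{CT}, and
\begin{equation}\label{dress}
R_\La=\wh R_\La+K\wh R_\La QR_\La=\wh R_\La+K\wh R_\La Q\wh R_\La+K^2\wh R_\La QR_\La Q\wh R_\La .
\end{equation}

\begin{lemma}[Quasi-locality]\label{lemql}
For $x,p\in\La$ and $r\ge1$,
\begin{equation}\label{ql}
\big\|\wh G_\La(x,p)\big\|\le C\e^{-c\abs{x-p}},\qquad\big\|\Pi_r^x\wh G_\La(x,p)(1-\Pi_r^x)\big\|\le C\e^{-c(r+\abs{x-p})}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is \eqref{CT}. For the second, apply \eqref{geo} to $\wh G_\La$ with $X=\La\cap B_r(x)$. The operator $\wh H_X$ commutes with $\Pi_r^x$, so the term $\wh G_X(x,p)$ does not contribute. The boundary terms add up to at most $Cr^{d-1}\e^{-cr}$. Now take the geometric mean with the first bound.
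\end{proof}

\begin{lemma}[A priori estimate]\label{lemapr}
For $s\in(0,1)$, $x,y\in\La$ and $r\ge1$,
\[
\E\norm{\Pi_r^xG_\La(x,y)\Pi_r^y}^s\le Cr^\kappa .
\]
\end{lemma}

\begin{proof}
The first two terms on the right of \eqref{dress} have total norm at most $1+K$. To treat the third, set $\pi^x_r=\Pi_r^x$ and $\pi_j^x=\Pi_j^x-\Pi_{j-1}^x$ for $j>r$, so that $\sum_{j\ge r}\pi_j^x=1$. Lemma~\ref{lemql}, used with radius $j-1$ when $j>r$, gives
\[
\big\|\Pi_r^x\wh G_\La(x,p)\pi_j^x\big\|\le C\e^{-c(j-r+\abs{x-p})}\quad\text{for }j\ge r.
\]
The same holds at $y$. Hence the third term contributes at most
\[
C\sum_{p,q\in\La}\ \sum_{j,k\ge r}\e^{-c(j-r+\abs{x-p})}\e^{-c(k-r+\abs{y-q})}\norm{Q\Pi_j^xG_\La(p,q)\Pi_k^yQ}.
\]
By Lemma~\ref{lemav} and \eqref{rank}, the last norm has $s$-th moment at most $C(jk)^\kappa$. The claim follows from the subadditivity of $a\mapsto a^s$.
\end{proof}

\subsection{Reduction to lower energies}

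\emph{From here to the end of Section~\ref{seckey} we assume $\Loc(E_*-\nu)$.} The constants below depend on $t$ only through $\max(t,1)$ and the constants in this hypothesis. The hypothesis enters only through the next lemma.

\begin{lemma}\label{lemred}
For $s\in(0,1)$ and $x,y\in\La$,
\[
\E\big\|P_-^{\La^c}G_\La(x,y)\big\|^s\le C\e^{-c\abs{x-y}}.
\]
\end{lemma}

\begin{proof}
By \eqref{spect}, on the subspace $\cN_{\La^c}=n$ the operator $R_\La(E)$ acts as the resolvent of $H_\La^0$ at $E-n\nu$, which is a restriction of $R_\La(E-n\nu)$. Therefore
\[
\big\|P_-^{\La^c}G_\La(x,y;E)\big\|\le\sup_{n\ge1}\norm{G_\La(x,y;E-n\nu)}.
\]
The terms with $E-n\nu\le-C_0-1$ obey a common deterministic bound by \eqref{CT}. The number of remaining terms is bounded, and $\Loc(E_*-\nu)$ applies to each of them.
\end{proof}

\subsection{Removing the dependence on the volume}

\begin{lemma}\label{lemunif}
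For every $s\in(0,1)$ and $x,y\in\La$,
\begin{equation}\label{unif}
\E\norm{G_\La(x,y)}^s\le C .
\end{equation}
Moreover, if $1\le r<\abs{x-y}$, then
\begin{equation}\label{cloud}
\E\norm{(1-\Pi_r^x)G_\La(x,y)}^{1/4}\le C\e^{-cr}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r\ge1$ and $X=\La\cap B_r(x)$. Since $1-\Pi_r^x\le P_-^{X^c}$, the identity \eqref{geo} gives
\begin{equation}\label{far}
\norm{(1-\Pi_r^x)G_\La(x,y)}\le\big\|P_-^{X^c}G_X(x,y)\big\|+t\sum_{(u,u')\in\partial X}\big\|P_-^{X^c}G_X(x,u)\big\|\norm{G_\La(u',y)}.
\end{equation}
We insert this, and the same bound with $x$ and $y$ exchanged, in
\[
\norm{G_\La(x,y)}\le\norm{\Pi_r^xG_\La(x,y)\Pi_r^y}+\norm{(1-\Pi_r^x)G_\La(x,y)}+\norm{(1-\Pi_r^y)G_\La(y,x)}.
\]
Fix $s<s_1<s_2<1$. By Lemmas~\ref{lemapr} and~\ref{lemred}, the result has the form
\begin{equation}\label{self}
\norm{G_\La(x,y)}\le Z+\sum_i\varepsilon_i\norm{G_\La(x_i,y_i)},\qquad\E Z^{s_2}\le Cr^\kappa,\quad\E\Big(\sum_i\varepsilon_i\Big)^{s_2}\le C\e^{-cr},
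\end{equation}
with at most $Cr^{d-1}$ deterministic pairs $(x_i,y_i)$.

Let $\tau(a)=\max_{x,y\in\La}\P\{\norm{G_\La(x,y)}>a\}$ and $M=\sup_{a\ge2}a^{s_1}\tau(a)$. When $r$ exceeds the diameter of $\La$, the sum in \eqref{self} is empty. Hence $M<\infty$.

If $\norm{G_\La(x,y)}>a$, then $Z>a/2$, or $\sum_i\varepsilon_i>1/(2a)$, or $\norm{G_\La(x_i,y_i)}>a^2$ for some $i$. Taking $r=\lceil C'\log a\rceil$ with a large constant $C'$, we obtain
\[
\tau(a)\le C(\log a)^\kappa\big(a^{-s_2}+\tau(a^2)\big)\quad\text{for }a\ge2 .
\]
Since $\tau(a^2)\le Ma^{-2s_1}$, there is $a_0$, independent of $\La$, such that $a^{s_1}\tau(a)\le C+M/2$ for $a\ge a_0$. So $M\le\max\{a_0^{s_1},2C\}$, which proves \eqref{unif}.

If $r<\abs{x-y}$, the first term on the right of \eqref{far} vanishes. Then \eqref{cloud} follows from the Cauchy--Schwarz inequality, Lemma~\ref{lemred}, and \eqref{unif}.
\end{proof}

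By \eqref{unif} and H\"older's inequality, for any $s,s'\in(0,1)$ there is $\theta>0$ such that
\begin{equation}\label{interp}
\E\norm{G_\La(x,y)}^s\le C\big(\E\norm{G_\La(x,y)}^{s'}\big)^\theta .
\end{equation}
It is thus enough to prove decay for one exponent.

\subsection{The Hilbert--Schmidt part of the Green function}

Lemma~\ref{lemav} requires Hilbert--Schmidt operators, so we introduce
\[
D_\La(x,y)=P_+^{\La^c}\big(G_\La(x,y)-\wh G_\La(x,y)\big)=K\sum_{p\in\La}\wh G_\La(x,p)\,QP_+^{\La^c}\,G_\La(p,y).
\]
This operator depends only on the potential in $\La$, and $D_\La(x,y)^*=D_\La(y,x)$. By \eqref{rank} and Lemmas~\ref{lemql} and~\ref{lemred}, for every $s\in(0,1)$,
\begin{equation}\label{D}
\Rank D_\La(x,y)\le C\abs\La^\kappa,\qquad\E\norm{G_\La(x,y)-D_\La(x,y)}^s\le C\e^{-c\abs{x-y}}.
\end{equation}
For $L\ge1$ we set
\[
\alpha(L)=\sup\E\norm{G_\La(x,y)}^{1/4},\qquad\beta(L)=\sup\E\norm{D_\La(x,y)}_{\HS}^{1/4},
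\]
where both suprema are over all $x,y,\La$ with $x,y\in\La\subset B_L(x)$ and $\abs{x-y}=L$. The rank bound alone compares $\beta(L)$ with $\alpha(L)$ at the cost of a power of $L$. In one dimension we cannot afford this loss, and the next lemma avoids it.

\begin{lemma}\label{lemHS}
For $1\le r<L$ we have $\beta(L)\le Cr^\kappa\alpha(L)+C\e^{-cr}$.
\end{lemma}

\begin{proof}
Let $D=D_\La(x,y)$, with $x,y,\La$ as in the definition of $\beta(L)$. Set $D^{(L)}=D$ and
\[
D^{(j)}=KP_+^{\La^c}\sum_{p\in\La\cap B_j(x)}\Pi_j^x\wh G_\La(x,p)\,\Pi_j^xQ\,G_\La(p,y)\quad\text{for }1\le j<L.
\]
Then $\Rank D^{(j)}\le Cj^\kappa$ for all $j\le L$. For $j<L$,
\begin{align*}
\big\|D-D^{(j)}\big\|\le{}&\norm{(1-\Pi_j^x)G_\La(x,y)}+\big\|\wh G_\La(x,y)\big\|+K\sum_{\abs{p-x}>j}\big\|\wh G_\La(x,p)\big\|\norm{G_\La(p,y)}\\
&+K\sum_{\abs{p-x}\le j}\big\|\Pi_j^x\wh G_\La(x,p)(1-\Pi_j^x)\big\|\norm{G_\La(p,y)}.
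\end{align*}
So $\E\|D-D^{(j)}\|^{1/4}\le C\e^{-cj}$, by Lemmas~\ref{lemql} and~\ref{lemunif}. We write $D=D^{(r)}+\sum_{j=r}^{L-1}(D^{(j+1)}-D^{(j)})$ and apply $\norm T_{\HS}\le(\Rank T)^{1/2}\norm T$ to each term. This gives
\[
\E\norm D_{\HS}^{1/4}\le Cr^\kappa\,\E\norm D^{1/4}+C\sum_{j\ge r}j^\kappa\e^{-cj}.
\]
Finally, $\E\norm D^{1/4}\le\alpha(L)+C\e^{-cL}$ by \eqref{D}.
\end{proof}

\subsection{Decoupling and a finite-volume criterion}

The following criterion is of the type introduced in \cite{ASFH}. A rescaling inequality with an additive error, similar to \eqref{rec}, was used for several particles in \cite{AW}.

\begin{lemma}\label{lemdec}
For all $L\ge1$,
\begin{equation}\label{rec}
\beta(2L+2)\le Ct^{1/2}L^{2d-2}\beta(L)^2+C\e^{-cL}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x,y\in\La\subset B_{2L+2}(x)$ with $\abs{x-y}=2L+2$. Set $X=\La\cap B_L(x)$ and $Y=\La\cap B_L(y)$. These sets are disjoint, and $u',v'\notin X\cup Y$ whenever $(u,u')\in\partial X$ and $(v,v')\in\partial Y$. By \eqref{geo} and its adjoint,
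\[
G_\La(x,y)=t^2\sum_{(u,u')\in\partial X}\ \sum_{(v,v')\in\partial Y}G_X(x,u)\,G_\La(u',v')\,G_Y(v,y).
\]
Let $W$ be the same sum with $G_X,G_Y$ replaced by $D_X,D_Y$. We make the two replacements one at a time, and use H\"older's inequality for three factors, together with \eqref{unif} and \eqref{D} for $s=3/4$. This yields $\E\norm{G_\La(x,y)-W}^{1/4}\le C\e^{-cL}$. By \eqref{D}, the same bound holds for $D_\La(x,y)-W$. The latter operator has rank at most $CL^\kappa$, so
\[
\E\norm{D_\La(x,y)-W}_{\HS}^{1/4}\le C\e^{-cL}.
\]

In each term of $W$, the two outer factors are independent of each other and of $V_{u'},V_{v'}$. Averaging first over these two variables with Lemma~\ref{lemav}, we get
\[
\E\norm{D_X(x,u)G_\La(u',v')D_Y(v,y)}_{\HS}^{1/4}\le C\beta(L)^2 .
\]
There are at most $CL^{2d-2}$ terms, and \eqref{rec} follows.
\end{proof}

\begin{lemma}\label{lemcrit}
There are $\varepsilon_*>0$ and $L_*\in\N$, independent of $E$, with the following property. If
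\begin{equation}\label{crit}
L_0^{2d-2}\beta(L_0)\le\varepsilon_*\quad\text{for some }L_0\ge L_*,
\end{equation}
then \eqref{loc} holds at the energy $E$ for all $s\in(0,1)$, with constants that depend on $E$ only through $L_0$.
\end{lemma}

\begin{proof}
Let $L_{j+1}=2L_j+2$, so that $L_j+2=2^j(L_0+2)$ and $L_{j+1}\le4L_j$. Set $a_j=C_1L_j^{2d-2}\beta(L_j)$. If $C_1\ge1$ is large enough, \eqref{rec} gives $a_{j+1}\le a_j^2+C\e^{-cL_j}$. Since $L_j\ge2^jL_0$, we can choose $L_*$ so that the last term is at most $\frac14\e^{-2^{j+1}}$ for all $j\ge0$. With $\varepsilon_*=(2\e C_1)^{-1}$, induction on $j$ gives $\beta(L_j)\le a_j\le\frac12\e^{-2^j}$.

Now let $\La$ be any finite set, and suppose $L_j<\abs{x-y}\le L_{j+1}$. We use \eqref{geo} with $X=\La\cap B_{L_j}(x)$, the Cauchy--Schwarz inequality, \eqref{unif} and \eqref{D}, and find
\[
\E\norm{G_\La(x,y)}^{1/8}\le CL_j^{d-1}\big(\beta(L_j)+\e^{-cL_j}\big)^{1/2}.
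\]
This decays exponentially in $\abs{x-y}$, because $2^j\ge\abs{x-y}/(2L_0+4)$. Distances up to $L_0$ are covered by \eqref{unif}, and the other exponents by \eqref{interp}.
\end{proof}

\section{Proof of the main theorem}\label{secproof}

In each of the three cases we assume $\Loc(E_*-\nu)$ and verify \eqref{crit} at a scale $L_0$ that does not depend on the energy. In cases (a) and (b) this proves $\Loc(E_*)$. Since $\Loc(-C_0-1)$ holds, finitely many such steps reach any given energy.

\subsection{One dimension}

Let $d=1$, fix $t>0$, assume $\Loc(E_*-\nu)$, and let $E\in[-C_0-1,E_*]$. We write $G_n=G_{\{0,\dots,n\}}$ and $\Av_Na_n=\frac1N\sum_{n=1}^Na_n$.

We will use a form of the two-constants theorem. Given $T\ge1$, choose $\gamma_T\in(0,1]$ such that the Poisson kernel $T/(\pi(v^2+T^2))$ is at least $\gamma_T\rho(v)$ for all $v\in\R$. Let $u$ be analytic in the lower half-plane, with $\abs u\le2$. The function $\log(\abs u/2)$ is nonpositive, and is bounded above by the Poisson integral of its boundary values. Hence $\log(\abs{u(-iT)}/2)\le\gamma_T\int\rho\log(\abs u/2)$, and Jensen's inequality gives
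\begin{equation}\label{two}
\abs{u(-iT)}\le2\Big(\int\abs{u(v)}\rho(v)\,dv\Big)^{\gamma_T}.
\end{equation}

\begin{lemma}\label{lemwall}
We have $\lim_{N\to\infty}\Av_N\E\norm{G_n(n,0)\xi}^{1/4}=0$, uniformly in $E$ and in the deterministic unit vector $\xi\in\cF$.
\end{lemma}

\begin{proof}
Let $\cC(z)=(z-i)/(z+i)$. On the closed upper half-plane this function is bounded by $1$ and has Lipschitz constant $2$. Set
\[
h_n=\langle\xi,G_n(0,0)\xi\rangle\in\R,\qquad f_n=\cC(h_n),\qquad\psi_n=tG_n(n,0)\xi .
\]
These are functions of $V_0,\dots,V_n$.

For $k>n$, the identity \eqref{geo} and its adjoint give $h_k=h_n+\langle\psi_n,G_k(n+1,n+1)\psi_n\rangle$. By the Schur complement formula, $G_k(n+1,n+1)=(V_{n+1}-A_{n,k})^{-1}$, where
\[
A_{n,k}=E-\Hf-w_{n+1}+t^2G_n(n,n)+t^2G_{\{n+2,\dots,k\}}(n+2,n+2).
\]
The last term is absent if $k=n+1$. The operator $A_{n,k}$ is self-adjoint on the domain of $\Hf$ and does not depend on $V_{n+1}$. Thus
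\begin{equation}\label{herg}
h_k=h_n+\zeta_{n,k}(V_{n+1}),\qquad\zeta_{n,k}(v)=\langle\psi_n,(v-A_{n,k})^{-1}\psi_n\rangle .
\end{equation}
For $\im v<0$, the function $\zeta_{n,k}$ is analytic and satisfies
\begin{equation}\label{herg2}
\im\zeta_{n,k}(v)\ge0,\qquad\abs{\zeta_{n,k}(v)}\le\norm{\psi_n}^2/\abs{\im v}.
\end{equation}
Almost surely, Lebesgue almost every real $v$ is in the resolvent set of $A_{n,k}$, by the observation following \eqref{spect}.

\smallskip
\emph{Step 1: $f_{n+1}$ is close to $f_n$ for most $n$.}
Fix $k=N+2$, and consider the martingale $M_n=\E(f_k\mid V_0,\dots,V_n)$. Its increments are orthogonal, so the numbers $\delta_n=\E\abs{M_{n+1}-M_n}$ satisfy $\sum_n\delta_n^2\le1$.

For $n<k$ and $\im v<0$, let $\Phi_n(v)$ be the average of $\cC(h_n+\zeta_{n,k}(v))$ over $V_{n+2},\dots,V_k$. This function is analytic in $v$ and bounded by $1$. By \eqref{herg} and dominated convergence, its boundary value at $v=V_{n+1}$ is $M_{n+1}$. We apply \eqref{two} to $\Phi_n-M_n$, with $V_0,\dots,V_n$ fixed, and then average over these variables using Jensen's inequality:
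\[
\E\abs{\Phi_n(-iT)-M_n}\le2\delta_n^{\gamma_T}.
\]
On the other hand, \eqref{herg2} and \eqref{unif} give
\[
\E\abs{\Phi_n(-iT)-f_n}\le2\,\E\min\big\{1,\norm{\psi_n}^2/T\big\}\le2T^{-1/4}\,\E\norm{\psi_n}^{1/2}\le CT^{-1/4}.
\]
Combining these two bounds for $n$ and for $n+1$, we obtain
\[
\E\abs{f_{n+1}-f_n}\le CT^{-1/4}+2\delta_n^{\gamma_T}+2\delta_{n+1}^{\gamma_T}+\delta_n\quad\text{for }n\le N.
\]
By concavity, $\Av_N\E\abs{f_{n+1}-f_n}\le CT^{-1/4}+5N^{-\gamma_T/2}$. Since $T$ is arbitrary,
\begin{equation}\label{step1}
\lim_{N\to\infty}\Av_N\E\abs{f_{n+1}-f_n}=0\quad\text{uniformly in $E$ and $\xi$}.
\end{equation}

\smallskip
\emph{Step 2: if $f_{n+1}$ is close to $f_n$, then $\psi_n$ is small.}
Now take $k=n+1$, write $A=A_{n,n+1}$ and $\zeta=\zeta_{n,n+1}$, and set
\[
u_n(v)=\cC(h_n+\zeta(v))-\cC(h_n)=\frac{2i\,\zeta(v)}{(h_n+\zeta(v)+i)(h_n+i)} .
\]
Since $u_n(V_{n+1})=f_{n+1}-f_n$, the inequality \eqref{two} with $T=1$ gives
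\begin{equation}\label{un}
\E\abs{u_n(-i)}\le2\big(\E\abs{f_{n+1}-f_n}\big)^{\gamma_1}.
\end{equation}

For $n\ge1$ let $Z_n=1+\sum_{x,y\in\{0,1,n-1,n\}}\norm{G_n(x,y)}$. By \eqref{unif}, $\E Z_n^s\le C$ for each $s<1$. The Green function solves
\[
(V_x+\Hf+w_x-E)G_n(x,y)=\delta_{xy}+t\sum_{x'\sim x}G_n(x',y).
\]
Together with \eqref{relbd}, this shows that
\begin{equation}\label{field}
\norm{\Hf G_n(n,0)}+\norm{\Hf G_n(0,n)}\le CZ_n .
\end{equation}
Consequently $\norm{(A-i)\psi_n}\le CZ_n^2$. Also $\abs{h_n}\le Z_n$ and $\abs{\zeta(-i)}\le CZ_n^2$, so the formula for $u_n$ gives
\[
\norm{(A+i)^{-1}\psi_n}^2=\im\zeta(-i)\le CZ_n^3\abs{u_n(-i)} .
\]
Since $\norm{\psi_n}^2=\langle(A-i)\psi_n,(A+i)^{-1}\psi_n\rangle$, it follows that $\norm{\psi_n}^4\le CZ_n^7\abs{u_n(-i)}$. By H\"older's inequality,
\[
\E\norm{\psi_n}^{1/4}\le C\big(\E Z_n^{7/15}\big)^{15/16}\big(\E\abs{u_n(-i)}\big)^{1/16}.
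\]
The lemma now follows from \eqref{un}, \eqref{step1} and concavity.
\end{proof}

The next step is to pass from a fixed vector to the operator norm.

\begin{lemma}\label{lemalpha}
We have $\lim_{L\to\infty}\alpha(L)=0$, uniformly in $E$.
\end{lemma}

\begin{proof}
Given $r,M\ge1$, let $\xi_1,\dots,\xi_J$ be an orthonormal basis for the range of the finite-rank projection $\Pi_r^0\,1_{[0,M]}(\Hf)$. Then
\[
\norm{G_n(n,0)}\le\sum_{j=1}^J\norm{G_n(n,0)\xi_j}+\norm{(1-\Pi_r^0)G_n(0,n)}+M^{-1}\norm{\Hf G_n(0,n)}.
\]
We use Lemma~\ref{lemwall} for the first term, \eqref{cloud} for the second (or \eqref{unif} when $n\le r$), and \eqref{field} for the third. This gives
\[
\limsup_{N\to\infty}\ \sup_E\ \Av_N\E\norm{G_n(n,0)}^{1/4}\le C\e^{-cr}+CM^{-1/4}.
\]
The left side is therefore zero. So, given $\varepsilon>0$, there is $N$ such that for each $E$ we can find $n\le N$ with $\E\norm{G_n(0,n)}^{1/4}\le\varepsilon$.

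Let $x,y\in\La$ with $y-x\ge N+2$; the case $y<x$ follows by taking adjoints. We may assume that $\La$ contains all sites between $x$ and $y$, since otherwise $G_\La(x,y)=0$. Let $\La'=\La\cap(x,\infty)$ and $I=\{x+1,\dots,x+n+1\}$. Applying \eqref{geo} to $\La'\subset\La$ and then to $I\subset\La'$, we get
\[
\norm{G_\La(x,y)}\le t^2\norm{G_\La(x,x)}\,\norm{G_I(x+1,x+n+1)}\,\norm{G_{\La'}(x+n+2,y)}.
\]
The middle factor has the law of $\norm{G_n(0,n)}$. By H\"older's inequality and \eqref{unif}, $\E\norm{G_\La(x,y)}^{1/12}\le C\varepsilon^{1/3}$. We conclude with \eqref{interp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}(a)]
In Lemma~\ref{lemHS}, let $L\to\infty$ and then $r\to\infty$. By Lemma~\ref{lemalpha}, $\beta(L)\to0$ uniformly in $E$. For $d=1$ there is no power of $L_0$ in \eqref{crit}, so this condition holds at a scale independent of $E$. Lemma~\ref{lemcrit} gives $\Loc(E_*)$, which completes the induction.
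\end{proof}

\subsection{Small hopping}

\begin{proof}[Proof of Theorem~\ref{thmmain}(b)]
Suppose that $\Loc(E_*-\nu)$ holds uniformly in $t\in(0,t']$, where $t'\le1$. Then all the constants of Section~\ref{seckey} are uniform in these $t$. By \eqref{unif} and Lemma~\ref{lemHS} with $r=1$, we have $\beta(L)\le C$ for $L\ge2$. For $L_0=2L+2$, Lemma~\ref{lemdec} then gives
\[
L_0^{2d-2}\beta(L_0)\le Ct^{1/2}L^{4d-4}+C\e^{-cL}.
\]
We obtain \eqref{crit} for all $t\le t_*$ by choosing first $L$ large and then $t_*\le t'$ small.
\end{proof}

\subsection{The bottom of the spectrum}

By part (a) we may assume $d\ge2$. A weak form of the Lifshitz tail estimate will suffice.

\begin{lemma}\label{lemlif}
Let $d\ge2$ and $B=B_L(0)$. For all large $L$,
\[
\P\big\{\inf\sigma(H_B)<E_0+2L^{-1/2}\big\}\le\e^{-c(\log L)^{4/3}}.
\]
\end{lemma}

\begin{proof}
Choose $a>0$ with $\P\{V_0\ge v_0+a\}>0$, and let $S=\{x\in B:V_x\ge v_0+a\}$. Set $\ell=\lceil(\log L)^{2/3}\rceil$. Outside an event of probability at most $\abs B\e^{-c\ell^d}$, every site of $B$ is within distance $\ell$ of $S$. We work outside this event.

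Let $\lambda=\inf\sigma(H_B)=\inf\sigma(H_B^0)$. We may assume $\lambda\le E_0+1$. In the standard basis the off-diagonal entries of $H_B^0$ are nonpositive. It therefore has a normalized ground state with nonnegative entries $\psi(x,m)$. Write $\abs m=\sum_um(u)$. Dropping nonnegative terms from the eigenvalue equation, we find
\begin{equation}\label{harn}
t\psi(x',m)\le(V_x+\nu\abs m-\lambda)\psi(x,m)\quad\text{for neighbors }x,x'\in B.
\end{equation}
By \eqref{relbd} and Markov's inequality, at least half of $\norm\psi^2$ is carried by the $m$ with $\nu\abs m\le4(E_0+1+C_0)$. For these $m$, \eqref{harn} reads $\psi(x',m)\le C\psi(x,m)$.

Each site of $B$ is joined to a site of $S$ within distance $\ell$ by a path in $B$ with at most $d\ell$ steps. Iterating along these paths gives $\sum_{x\in S}\norm{\psi(x)}^2\ge\e^{-C\ell}$. Hence
\[
\lambda\ge E_0+\sum_{x\in B}(V_x-v_0)\norm{\psi(x)}^2\ge E_0+a\e^{-C\ell}\ge E_0+2L^{-1/2}
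\]
for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}(c)]
Since $\Loc(E_0-\nu/2)$ holds by \eqref{CT}, the results of Section~\ref{seckey} are available for $E\le E_0+\nu/2$. Let $L$ be large and $E\le E_0+L^{-1/2}$.

If $\La\subset B_L(x)$, then $\inf\sigma(H_\La)\ge\inf\sigma(H_{B_L(x)})$. Outside the translate of the event in Lemma~\ref{lemlif}, the estimate \eqref{CT} thus gives $\norm{G_\La(x,y)}\le2L^{1/2}\e^{-cL^{1/2}}$ for $\abs{x-y}=L$. On that event we use the Cauchy--Schwarz inequality and \eqref{unif}. It follows that $\alpha(L)\le C\e^{-c(\log L)^{4/3}}$.

Lemma~\ref{lemHS} with $r=L-1$ now shows that, for some large $L_0$, the condition \eqref{crit} holds at all $E\in[-C_0-1,E_0+L_0^{-1/2}]$. This proves $\Loc(E_0+L_0^{-1/2})$.
\end{proof}

\section{Dynamical localization}\label{secdyn}

We pass from a fixed energy to all energies by comparing two independent boxes, as in \cite{DK,ETV,EK}. Here we cannot sum over eigenfunctions, because $\chi_x1_{(-\infty,E']}(H)$ need not be compact. We sum instead over short energy intervals, using the orthogonality of their spectral projections.

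\begin{proof}[Proof of Corollary~\ref{cordyn}]
We may assume that $E'>-C_0$ and that $\abs{x-y}$ is large. Let $L=\lfloor(\abs{x-y}-1)/2\rfloor$, so that $X=B_L(x)$ and $Y=B_L(y)$ are disjoint. Let $\mu$ be the decay rate in \eqref{loc} for $s=1/2$, and set $\eta=\e^{-\mu L/4}$. Partition $[-C_0,E']$ into at most $C/\eta$ intervals $J_i$ of length at most $\eta$, and fix points $E_i\in J_i$. We exclude two events.

The first is that, for some $i$,
\[
t\sum_{(u,u')\in\partial X}\norm{G_X(x,u;E_i)}>\eta,
\]
or that the same happens for $Y$ and $y$. By \eqref{loc} and Markov's inequality, this event has probability at most $CL^{d-1}\eta^{-3/2}\e^{-\mu L}\le C\e^{-cL}$.

The second is that some $E_i$ lies within $\eta^{1/4}$ of both $\sigma(H_X)$ and $\sigma(H_Y)$. For large $L$, there is then $\lambda\in\sigma(H_Y)$ with $\lambda\le E_*$ and $\dist(\lambda,\sigma(H_X))\le2\eta^{1/4}$. By \eqref{relbd}, the min-max principle and the counting in \eqref{rank}, $H_Y^0$ has at most $CL^\kappa$ eigenvalues up to $E_*$. By \eqref{spect}, the set $\sigma(H_Y)\cap(-\infty,E_*]$ also has at most $CL^\kappa$ points, and it is independent of $H_X$. For a fixed $\lambda\le E_*$,
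\[
\P\big\{\norm{R_X(\lambda)}\ge\tfrac12\eta^{-1/4}\big\}\le C\eta^{1/8}\sum_{p,q\in X}\E\norm{G_X(p,q;\lambda)}^{1/2}\le CL^{2d}\eta^{1/8}.
\]
So the second event also has probability at most $C\e^{-cL}$.

Suppose that neither event occurs. Let $\Delta$ be the union of the $J_i$ with $\dist(E_i,\sigma(H_X))>\eta^{1/4}$, and let $\Delta'$ be the union of the others. For $J_i\subset\Delta$, we apply \eqref{geo0} with $z=E_i$ to vectors in $\Ran1_{J_i}(H)$, and obtain
\[
\norm{\chi_x1_{J_i}(H)}\le\eta\norm{R_X(E_i)}+\eta\le2\eta^{3/4}.
\]
Therefore
\[
\norm{\chi_x1_\Delta(H)}^2=\norm{\chi_x1_\Delta(H)\chi_x^*}\le\sum_{J_i\subset\Delta}\norm{\chi_x1_{J_i}(H)}^2\le C\eta^{1/2}.
\]
For $J_i\subset\Delta'$ we have $\dist(E_i,\sigma(H_Y))>\eta^{1/4}$, so in the same way $\norm{\chi_y1_{\Delta'}(H)}^2\le C\eta^{1/2}$. Since $H\ge-C_0$, every $f\in\mathcal B(E')$ satisfies
\[
\norm{\chi_xf(H)\chi_y^*}\le\norm{\chi_x1_\Delta(H)}+\norm{\chi_y1_{\Delta'}(H)}\le C\eta^{1/4}.
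\]
On the two excluded events the left side is at most $1$. This proves \eqref{dyn}.
\end{proof}

\section{Pure point spectrum}\label{secpp}

The bound \eqref{dyn} confines the particle, but does not by itself prevent phonons from drifting away. To exclude continuous spectrum we reduce the energy once more. The following deterministic lemma is a local counterpart of the HVZ theorem for massive fields \cite{DG}. We write $\norm\cdot_{\mathrm{ess}}$ for the distance to the compact operators.

\begin{lemma}\label{lemess}
For every $\theta\in C_c(\R)$ and $x\in\Z^d$,
\[
\norm{\chi_x\theta(H)}_{\mathrm{ess}}\le\max_{n\ge1}\norm{\chi_x\theta(H+n\nu)}.
\]
\end{lemma}

\begin{proof}
Let $X=B_r(x)$. We claim that
\begin{equation}\label{approx}
\lim_{r\to\infty}\norm{\chi_x\varphi(H)-\chi_x\varphi(H_X)1_X}=0\quad\text{for all }\varphi\in C_0(\R).
\end{equation}
For $\varphi(\lambda)=(\lambda-z)^{-1}$ with $z\notin\R$, this follows from \eqref{geo0} and \eqref{CT}. Such functions span a dense subspace of $C_0(\R)$, which proves the claim.

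By \eqref{spect}, the operator $\theta(H_X)P_+^{X^c}$ is compact, and
\[
\big\|\chi_x\theta(H_X)P_-^{X^c}\big\|\le\max_{n\ge1}\norm{\chi_x\theta(H_X+n\nu)}.
\]
Since $H_X\ge-C_0$, only a finite set of $n$, independent of $r$, contributes. Now let $r\to\infty$ and use \eqref{approx} on both sides.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corpp}]
Fix $E'<E_*$. By Corollary~\ref{cordyn}, there is $c>0$ such that almost surely
\begin{equation}\label{as}
\sum_{x\in\Z^d}\e^{c\abs{x-y}}\sup_{f\in\mathcal B(E')}\norm{\chi_xf(H)\chi_y^*}<\infty\quad\text{for all }y\in\Z^d.
\end{equation}
We fix such a potential. Let $\Sigma$ be the countable set of all numbers $\lambda+n\nu$, where $\lambda$ is an eigenvalue of $H$ and $n\in\N_0$. For a nonempty compact set $F\subset\R$ and $j\in\N$, let
\[
\theta_j^F(\lambda)=\min\big\{1,\max\{0,\,2-j\dist(\lambda,F)\}\big\}.
\]
We claim that every such $F\subset(-\infty,E']\setminus\Sigma$ satisfies
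\begin{equation}\label{claim}
1_F(H)=0\quad\text{and}\quad\lim_{j\to\infty}\big\|\chi_x\theta_j^F(H)\big\|=0\ \text{ for all }x.
\end{equation}
This is clear if $\max F<-C_0$. We proceed by induction on $\max F$, in steps of $\nu$.

For $n\ge1$ the set $F-n\nu$ also avoids $\Sigma$, so it satisfies \eqref{claim} by the induction hypothesis. We have $\theta_j^F(H+n\nu)=\theta_j^{F-n\nu}(H)$, and this vanishes for all $j$ once $n$ is large. Lemma~\ref{lemess} therefore gives
\begin{equation}\label{essto0}
\lim_{j\to\infty}\big\|\chi_x\theta_j^F(H)\big\|_{\mathrm{ess}}=0 .
\end{equation}
Since $1_F=\theta_j^F1_F$, the operator $\chi_x1_F(H)$ is compact for every $x$.

Let $\psi=1_F(H)\chi_y^*\xi$, with $y\in\Z^d$ and $\xi\in\cF$. As $F$ contains no eigenvalue, $\psi$ lies in the continuous subspace of $H$. By the RAGE theorem (see, e.g., \cite{AWbook}), for every $r$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\sum_{\abs x\le r}\norm{\chi_x\e^{-i\tau H}\psi}^2d\tau=0 .
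\]
By \eqref{as}, the sum over $\abs x>r$ tends to zero as $r\to\infty$, uniformly in $\tau$. Hence $\psi=0$, and so $1_F(H)=0$.

It follows that $\theta_k^F(H)\to0$ strongly as $k\to\infty$. For $k\ge2j$ we have $\theta_k^F=\theta_j^F\theta_k^F$, so
\[
\limsup_{k\to\infty}\big\|\chi_x\theta_k^F(H)\big\|\le\big\|\chi_x\theta_j^F(H)\big\|_{\mathrm{ess}}.
\]
Together with \eqref{essto0}, this completes the proof of \eqref{claim}.

By inner regularity of the spectral measures, the spectral projection of $H$ for $(-\infty,E']\setminus\Sigma$ vanishes. Since $\Sigma$ is countable, the spectrum in $(-\infty,E']$ is pure point.

Finally, let $\lambda\le E'$ be an eigenvalue. As $y$ runs over $\Z^d$ and $\xi$ over the standard basis of $\cF$, the vectors $1_{\{\lambda\}}(H)\chi_y^*\xi$ span a dense subspace of its eigenspace. Each of them decays exponentially by \eqref{as}. The Gram--Schmidt procedure takes only finite linear combinations, so it yields an orthonormal basis with the same property. We conclude by letting $E'\uparrow E_*$ along a sequence. For $d=1$, Theorem~\ref{thmmain}(a) allows us also to let $E_*\to\infty$.
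\end{proof}

\begin{thebibliography}{99}

\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~H.~Schenker and G.~Stolz, Moment analysis for localization in random Schr\"odinger operators, \emph{Invent. Math.} \textbf{163} (2006), 343--413.

\bibitem{ASFH} M.~Aizenman, J.~H.~Schenker, R.~M.~Friedrich and D.~Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, \emph{Comm. Math. Phys.} \textbf{224} (2001), 219--253.

\bibitem{AW} M.~Aizenman and S.~Warzel, Localization bounds for multiparticle systems, \emph{Comm. Math. Phys.} \textbf{290} (2009), 903--934.

\bibitem{AWbook} M.~Aizenman and S.~Warzel, \emph{Random Operators}, Graduate Studies in Mathematics \textbf{168}, American Mathematical Society, 2015.

\bibitem{An} P.~W.~Anderson, Absence of diffusion in certain random lattices, \emph{Phys. Rev.} \textbf{109} (1958), 1492--1505.

\bibitem{BF} F.~X.~Bronold and H.~Fehske, Anderson localization of polaron states, \emph{Phys. Rev. B} \textbf{66} (2002), 073102.

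\bibitem{CKM} R.~Carmona, A.~Klein and F.~Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} \textbf{108} (1987), 41--66.

\bibitem{CS} V.~Chulaevsky and Y.~Suhov, Multi-particle Anderson localisation: induction on the number of particles, \emph{Math. Phys. Anal. Geom.} \textbf{12} (2009), 117--139.

\bibitem{DG} J.~Derezi\'nski and C.~G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians, \emph{Rev. Math. Phys.} \textbf{11} (1999), 383--450.

\bibitem{DK} H.~von Dreifus and A.~Klein, A new proof of localization in the Anderson tight binding model, \emph{Comm. Math. Phys.} \textbf{124} (1989), 285--299.

\bibitem{EK} A.~Elgart and A.~Klein, Localization in the random XXZ quantum spin chain, \emph{Forum Math. Sigma} \textbf{12} (2024).

\bibitem{EK2} A.~Elgart and A.~Klein, Many-body localization for the random XXZ spin chain in fixed energy intervals, arXiv:2602.01441.

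\bibitem{ETV} A.~Elgart, M.~Tautenhahn and I.~Veseli\'c, Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method, \emph{Ann. Henri Poincar\'e} \textbf{12} (2011), 1571--1599.

\bibitem{GMP} I.~Ya.~Goldsheid, S.~A.~Molchanov and L.~A.~Pastur, A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator, \emph{Funct. Anal. Appl.} \textbf{11} (1977), 1--8.

\bibitem{Ho} T.~Holstein, Studies of polaron motion. Part I. The molecular-crystal model, \emph{Ann. Physics} \textbf{8} (1959), 325--342.

\bibitem{JS} H.~Jiang and Y.~Shi, All-disorder localization for the one-dimensional Anderson model with power-law hopping, arXiv:2611.02724.

\bibitem{Ko} S.~Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in \emph{Stochastic Analysis (Katata/Kyoto, 1982)}, North-Holland, 1984, 225--247.

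\bibitem{KS} H.~Kunz and B.~Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, \emph{Comm. Math. Phys.} \textbf{78} (1980), 201--246.

\bibitem{MS} R.~Mavi and J.~Schenker, Localization in the disordered Holstein model, \emph{Comm. Math. Phys.} \textbf{364} (2018), 719--764.

\bibitem{MS2} R.~Mavi and J.~Schenker, Resonant tunneling in a system with correlated pure point spectrum, \emph{J. Math. Phys.} \textbf{60} (2019).

\bibitem{OAI} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{SS} B.~Simon and T.~Spencer, Trace class perturbations and the absence of absolutely continuous spectra, \emph{Comm. Math. Phys.} \textbf{125} (1989), 113--125.

\bibitem{SW} B.~Simon and T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), 75--90.

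\end{thebibliography}

\end{document}
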